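\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^2}
\newcommand{\hP}{\widehat{\mathbb P}^2}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\epsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\linf}{\ell_\infty}
\newcommand{\Zi}{Z_{\rm inst}}
\newcommand{\Zp}{Z_{\rm pert}}

\begin{document}

\title[Montonen-Olive duality of classical type]
{The Montonen-Olive duality for instanton partition functions of classical type}
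\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bloch-Okounkov functions are correlation functions of a supersymmetric $U(1)$ gauge theory, and their coefficients are quasimodular forms. For a simple gauge group, $S$-duality predicts that the instanton partition function with adjoint matter is quasimodular too, and that inverting the coupling replaces the group by its Langlands dual.

We prove both predictions in types $B,C,D$, at arbitrary rank, for arbitrary equivariant parameters, and to all orders in the expansion at large Coulomb parameter. The partition functions are defined by the equivariant Chern-Schwartz-MacPherson classes of the instanton moduli spaces. In particular, those of $SO(2l+1)$ and $Sp(2l)$ are formal Fourier transforms of one another. The proof rests on a blowup formula, and it applies to all simple types except $E_8,F_4,G_2$.
\end{abstract}

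\maketitle
\tableofcontents

\section{Introduction}

\subsection{The earlier works}

The theorem of Bloch and Okounkov \cite{BO} evaluates certain traces on the infinite wedge space and shows that, after normalization, their Taylor coefficients are quasimodular forms. These traces are correlation functions of the four-dimensional $U(1)$ gauge theory with a massless adjoint hypermultiplet; see \cite{NO,CO} for this theory and its massive version. Cheng and Wang \cite{CW} and Taylor and Wang \cite{TW} studied analogues attached to the classical groups by Howe duality. Taylor and Wang asked whether there are supersymmetric gauge theories with these gauge groups behind them.

The nonabelian version of the above $U(1)$ theory is the $\mathcal N=2^*$ theory, whose partition function was introduced by Nekrasov \cite{Nek}. Here the counterpart of the Bloch-Okounkov theorem is a prediction of the Montonen-Olive duality \cite{MO,GNO,VW}. Minahan, Nemeschansky and Warner \cite{MNW} found quasimodular forms and a modular anomaly equation in the mass expansion of the $SU(N)$ prepotential. For $SU(2)$ with equivariant parameters, the duality was interpreted as a Fourier transform in \cite{GMM,Nem,BFG}.

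Bill\`o, Frau, Fucito, Lerda and Morales \cite{B1,B2} formulated the prediction for all simple groups, derived the anomaly equation from it, and tested it at low instanton numbers. In types $B$ and $C$ it relates two different theories. The substitution $\tau\mapsto-1/2\tau$ should turn the count of $SO(2l+1)$-instantons into the count of $Sp(2l)$-instantons, although for $l\ge3$ the two moduli spaces have different dimensions.

\subsection{The goal}

This paper proves the prediction for the orthogonal and symplectic groups. Let $\g$ be the Lie algebra of the gauge group and ${}^L\g$ its Langlands dual. Put $r=2$ in types $B,C$ and $r=1$ otherwise. The partition function $\cZ_\g$ depends on a point $a$ of the Cartan subalgebra, equivariant parameters $\e_1,\e_2$, a mass $m$, and $q=e^{2\pi i\tau}$. We expand it at large $a$. Our main result, Theorem~\ref{th:main}, says that the term of order $d$ is a quasimodular form of weight $d$ for $\Gamma_0(r)$, that
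$$
\frac{\partial\cZ_\g}{\partial E_2}=\frac{\e_1\e_2}{24}\,\nabla_a^2\cZ_\g ,
$$
and that, up to a factor independent of $a$,
$$
\cZ_\g\Big(-\frac1{r\tau},\sqrt r\,\tau a\Big)
=\exp\Big(\frac{\e_1\e_2}{4\pi i\tau}\nabla_a^2\Big)\cZ_{{}^L\g}(\tau,a).
$$
The argument is uniform, and it covers types $A$, $E_6$ and $E_7$ as well. We also express the term linear in $m$ through the Bloch-Okounkov $1$-point function.

The definition of $\cZ_\g$ needs a comment. One wants to integrate the Chern polynomial of the tangent bundle over the moduli space of instantons. Nekrasov does this on a smooth partial compactification which is special to type $A$. We use the Chern class of MacPherson, which needs no smooth model. In type $A$ this gives Nekrasov's function up to an explicit factor independent of $a$.

\subsection{Our approach}

The first step is a blowup formula, one for each topological type of bundle on the blowup of $\C^2$. The method of blowup equations is due to Nakajima and Yoshioka \cite{NY}, who treated pure gauge theory and, for general groups, had to assume some geometric properties of Uhlenbeck spaces. In type $A$ the formula with adjoint matter was proved by Kuhn, Leigh and Tanaka \cite{KLT} by wall-crossing. We compute one side from Euler characteristics of spaces of modifications along the exceptional curve, in the spirit of Kapranov \cite{Ka}. We compute the other side by showing that the singular moduli spaces factorize formally at each torus fixed point.

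The second step shows that, at each fixed $\tau$, these equations have only one suitably normalized solution. It uses the existence of at least two topological types. It also shows that the $q$-series in question converge in the unit disc.

The last step is Poisson summation, which exchanges the theta functions in the equations for $\g$ with those for ${}^L\g$. The duality then follows from uniqueness. Physicists have observed before that blowup equations are compatible with modular transformations and anomaly equations \cite{HSW,Su}.

\subsection{Open questions}

Types $E_8,F_4,G_2$ have a single topological type, and we do not prove the theorem for them. For orthogonal and symplectic groups the physics literature computes the partition function by contour integrals. We do not prove that these agree with our definition, although we check some terms in Section~\ref{sec:first}. Finally, the question of \cite{TW} in its literal form concerns $n$-point insertions, and it would be interesting to include them in the duality.

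\subsection{Organization}

Section~\ref{sec:prelim} collects facts on theta functions and Chern classes. Section~\ref{sec:Z} defines the partition functions and states the main theorem. The three steps above occupy Sections~\ref{sec:blowup}, \ref{sec:unique} and \ref{sec:dual}.

\section{The preliminaries}\label{sec:prelim}

\subsection{Root systems and theta functions}

Throughout, $\g$ is a simple Lie algebra of rank $l$ and of type $A,B,C,D,E_6$ or $E_7$. We identify a Cartan subalgebra $\mathfrak t$ with its dual by the invariant form for which long roots have $(\alpha,\alpha)=2$. Let $Q\subset P$ be the root and weight lattices, and $Q^\vee\subset P^\vee$ the coroot and coweight lattices. We realize the root system of ${}^L\g$ in the same space, with roots $\alpha^\vee/\sqrt r$. Its coroot and coweight lattices are $\sqrt r\,Q$ and $\sqrt r\,P$. The polynomial
$$\Pi(a)=\prod_{\alpha>0}\alpha(a)$$
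is harmonic, and up to a constant it is the same for $\g$ and ${}^L\g$.

For a coset $\nu\in P^\vee/Q^\vee$ and $\xi\in\mathfrak t$, put
$$
\vartheta_\nu(\tau,\xi)=\sum_{k\in\nu}q^{(k,k)/2}e^{(k,\xi)},\qquad
\theta_\nu=\vartheta_\nu(\tau,0),\qquad \theta_\nu'=q\frac{d\theta_\nu}{dq}.
$$
Since $\nu$ is stable under the Weyl group,
\begin{equation}\label{eq:taylor}
\vartheta_\nu(\tau,\xi)=\theta_\nu+\frac{\theta_\nu'}{l}(\xi,\xi)+O(\xi^3).
\end{equation}
Write ${}^L\vartheta$ for the theta functions of ${}^L\g$. Poisson summation gives
\begin{multline}\label{eq:poisson}
\vartheta_\nu\Big(-\frac1{r\tau},\frac{\xi}{\sqrt r\,\tau}\Big)\\
=\frac{(r\tau/i)^{l/2}}{\operatorname{covol}Q^\vee}\,
e^{(\xi,\xi)/4\pi i\tau}\sum_{\mu\in P/Q}e^{-2\pi i(\mu,\nu)}\;{}^L\vartheta_{\sqrt r\mu}(\tau,\xi).
\end{multline}
The matrix $(e^{-2\pi i(\mu,\nu)})$ is invertible.

\begin{lemma}\label{lem:wr}
The Wronskians $w_{\nu\mu}=\theta_\nu\theta_\mu'-\theta_\mu\theta_\nu'$, for $\nu,\mu\in P^\vee/Q^\vee$, have no common zero in the upper half plane.
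\end{lemma}

\begin{proof}
Let $\phi_2,\phi_3,\phi_4$ be the Jacobi theta constants. They have no zeros, and neither does the derivative of the modular function $(\phi_2/\phi_3)^4=1-(\phi_4/\phi_3)^4$. In types $B$ and $D$ the span of the $\theta_\nu$ contains $\phi_3^l$ and $\phi_4^l$. In type $C$ it contains $\phi_3(2\tau)^l$ and $\phi_2(2\tau)^l$. This settles these types.

In types $E_6$ and $E_7$ the span has dimension two. Its Wronskian is a modular form of weight $l+2$ with a character of finite order. It vanishes at the cusp to order $2/3$, respectively $3/4$, which equals $(l+2)/12$. By the valence formula it has no other zero.

In type $A_{N-1}$ put $\phi(z)=\sum_nq^{n^2/2}e^{nz}$. Then $\phi^N=\sum_\nu\theta_\nu g_\nu$, where $g_\nu=\sum_{n\equiv\nu\,(N)}q^{n^2/2N}e^{nz}$. Applying $q\partial_q-\frac1{2N}\partial_z^2$ gives
$\sum_\nu\theta'_\nu g_\nu=\frac{N-1}2\phi^N\partial_z^2\log\phi$.
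Since $\partial_z^2\log\phi$ is not constant in $z$, the vectors $(\theta_\nu)$ and $(\theta'_\nu)$ are independent.
\end{proof}

\subsection{Equivariant Chern classes of constructible functions}

Let $\TT$ be a torus. All $\TT$-schemes of finite type below embed equivariantly in projective spaces. The equivariant MacPherson transformation \cite{Ma,Oh} sends an invariant constructible function $\varphi$ on $X$ to an equivariant homology class $c_*(\varphi)$. It is additive, it commutes with proper pushforward and with external products, and $c_*(1_X)=c(TX)\cap[X]$ for smooth $X$. Functions are pushed forward by taking Euler characteristics of fibers.

Suppose $X^\TT$ is finite. After localization we have $c_*(\varphi)=\sum_{x\in X^\TT}c_x[x]$, where the $c_x$ are rational functions of $u\in\operatorname{Lie}\TT$ (cf. \cite{We}). Put
$$I_x(\varphi)=c_x(-u/m),\qquad I(\varphi)=\sum_xI_x(\varphi).$$
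Then $I$ is invariant under proper pushforward and multiplicative under external products. At a smooth point, $I_x(1_X)=\prod(w-m)/w$, the product being over the tangent weights.

Let $U\subset X$ be a smooth invariant open subscheme. Let $\rho:\tilde X\to\overline U$ be an equivariant log resolution which is an isomorphism over $U$, with boundary $D=\bigcup D_i$. Inclusion-exclusion gives $c_*(1_U)=\rho_*\big(c(T\tilde X)\prod_i(1+D_i)^{-1}\big)$. Hence
\begin{equation}\label{eq:res}
I_x(1_U)=\sum_{F}\int_F\frac{\prod_j(w_j-m)}{e(N_F)}\prod_i\frac m{m-D_i}
=\sum_F\int_F\frac{\prod_j(v_j-m)}{e(N_F)} .
\end{equation}
Here $F$ runs over the components of $\tilde X^\TT$ lying over $x$, and $w_j$ and $v_j$ are the equivariant Chern roots of $T\tilde X$ and $T\tilde X(-\log D)$. Thus $I_x(1_U)$ is a polynomial in $m$, and the denominators of its coefficients are products of weights of $\TT$.

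\begin{lemma}\label{lem:csm}
(1) $I_x(1_U)$ depends only on the completed local ring $\widehat\cO_{X,x}$ with its $\TT$-action and on the preimage of $U$ in $\operatorname{Spec}\widehat\cO_{X,x}$.

(2) Suppose a subtorus $T$ has no fixed point in $U$. Then $I_x(1_U)$ is divisible by $m$, and it tends to $0$ when $u$ goes to infinity in a generic direction of $\operatorname{Lie}T$.
\end{lemma}

\begin{proof}
(1) By flatness, the given data determine the completed local ring of $\overline U$. Reduced excellent schemes of characteristic zero have log resolutions which are functorial for regular morphisms \cite{Te}, and we use these. The base change of $(\tilde X,D)$ to $\operatorname{Spec}\widehat\cO_{\overline U,x}$ is then determined by the data. So is the action of each element of $\TT$ on it, because $\rho$ is birational. Formula \eqref{eq:res} involves only the formal neighborhood of $\rho^{-1}(x)$.

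(2) Given $F$, let $F'$ be the component of $\tilde X^T$ containing it. It misses $U$, so it lies in some $D_i$. The $T$-invariant part of $T\tilde X|_F$ is tangent to $F'$, so $T$ acts nontrivially on $\cO(D_i)|_F$. Thus one factor $m/(m-D_i)$ in \eqref{eq:res} tends to $0$, while the rest of the integrand stays bounded. Moreover $T\tilde X(-\log D)|_{D_i}$ has a trivial line subbundle, which gives the factor $m$.
\end{proof}

\subsection{Additional notations}

Let $K=\C(\e_1,\e_2)$ and $\hbar=\e_1+\e_2$. For any function $f$ of $\e_1,\e_2$ and other variables, put
$$f^{(1)}=f(\e_1,\e_2-\e_1),\qquad f^{(2)}=f(\e_1-\e_2,\e_2),$$
$$\mathsf Tf=f^{(1)}+f^{(2)}-f,\qquad \mathsf U_jf=\e_1^jf^{(1)}+\e_2^jf^{(2)}\quad(j\ge1).$$
The function $\kappa=m(\hbar-m)/\e_1\e_2$ satisfies
\begin{equation}\label{eq:kappa}
\mathsf T\kappa=0,\qquad \mathsf U_1\kappa=m,\qquad \mathsf U_2\kappa=m^2,\qquad \kappa|_{m=\e_1}=1 .
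\end{equation}

Let $R_d$ be the space of rational functions of $a\in\mathfrak t$ which are homogeneous of degree $-d$ and whose denominators are products of real linear forms. Put $\cR_d=K[m]\otimes_\C R_d$. We call a formal series
$$Y=\Pi^\kappa\Big(1+\sum_{d\ge1}Y_d\Big),\qquad Y_d\in\cR_d,$$
\emph{admissible} if every $Y_d$ vanishes at $m=\e_1$. Here $\Pi^\kappa$ is a symbol with the usual logarithmic derivatives, so the notion is the same for $\g$ and ${}^L\g$. The gradient $\nabla$ is taken in $a$, and degrees are degrees in $a$ unless we say otherwise.

Finally, the formal Laplace transform $\Lambda_x$ is defined on power series in $t$ by $\Lambda_x[1]=-\log x$ and $\Lambda_x[t^j]=(j-1)!\,x^{-j}$ for $j\ge1$. As expansions at large $x$,
\begin{equation}\label{eq:shift}
\Lambda_{x+c}[f]=\Lambda_x[e^{-ct}f].
\end{equation}

\section{Instanton partition functions of classical type}\label{sec:Z}

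\subsection{Framed sheaves with $H$-structure}

Let $V$ be the vector representation of $\g$ in classical type, and the representation of dimension $27$ or $56$ in type $E_6$ or $E_7$. All its weights have multiplicity one. Put $N=\dim V$ and define the Dynkin index $\iota$ by $\operatorname{tr}_V(a^2)=\iota\,(a,a)$. Let $H\subset GL(V)$ be the connected subgroup with Lie algebra $\h=\g\oplus\C$, and let $T$ be its maximal torus. The cocharacter lattice $X_*(T)$ maps onto $P^\vee$, with kernel generated by the scalars. For $k\in X_*(T)$, the expressions $(k,k)$ and $a+\e_ik$ refer to the image of $k$.

Let $p:\hP\to\PP$ be the blowup of the origin of $\C^2=\PP\setminus\linf$, with exceptional curve $C$. Let $S$ be $\PP$ or $\hP$. We recall some facts from \cite[\S\S2--3]{NY}. Torsion free sheaves $E$ on $S$, locally free near $\linf$ and with a framing $E|_{\linf}\cong V\otimes\cO$, have a fine moduli space $\cM(S)$. For fixed Chern classes it is smooth and quasi-projective. The torus $\TT=T\times(\C^*)^2$ acts on it, the scalars acting trivially, and we write $(a,\e_1,\e_2)$ for the equivariant parameters. Since $V$ is multiplicity free, a fixed sheaf is a direct sum of sheaves of rank one. So there are finitely many fixed points with given Chern classes.

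The affine Uhlenbeck variety $M_0(c)$ parametrizes pairs of a framed bundle $E'$ on $\PP$ and an effective $0$-cycle on $\C^2$ of degree $c-c_2(E')$. It has a single fixed point. The part of $\cM(\PP)$ with $c_2=c$ has a projective equivariant morphism to $M_0(c)$, which is the identity on bundles. The part of $\cM(\hP)$ with fixed $c_2$ and with $c_1=jC$, $0\le j<N$, has a projective equivariant morphism $\varpi$ to some $M_0(c)$. It sends a bundle $E$ to $(p_*E)^{\vee\vee}$ together with a multiple of the origin.

An \emph{$H$-structure} on a sheaf of rank $N$, or on a flat family of such sheaves, is a reduction of the structure group to $H$ over the open set where it is locally free (cf. \cite{GS}). For framed sheaves we require it to be the standard one on $\linf$. For example, the bundles
$$E_k=\bigoplus_\mu V_\mu\otimes\cO(\mu(k)C),\qquad k\in X_*(T),$$
on $\hP$ have $H$-structures. The sum is over the weights of $V$.

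\begin{lemma}\label{lem:N}
(1) Over a local Artin $\C$-algebra, a framed family has at most one $H$-structure. There is a closed subscheme $\cN(S)\subset\cM(S)$ whose points over such algebras are the families which have one.

(2) The open subscheme $\cB(S)\subset\cN(S)$ of locally free sheaves is smooth.

(3) The only $T$-fixed point of $\cB(\PP)$ is the trivial bundle. The $T$-fixed points of $\cB(\hP)$ are the $E_k$.
\end{lemma}

\begin{proof}
We use the following observation, which is also valid over an Artin base.

$(*)$ If a vector bundle on a Zariski neighborhood of $\linf$ is trivial on $\linf$, then a section vanishing on $\linf$ is zero.

\noindent Indeed, its leading term along $\linf$ would be a section of a sum of copies of $\cO_{\linf}(-j)$ with $j>0$.

(1) Since $H$ is reductive, $GL(V)/H$ is affine. So it is the closed orbit of a vector $s_0$ in a representation $W=\bigoplus_i\operatorname{Hom}(V^{\otimes p_i},(\det V)^{n_i})$. Put $W(E)=\bigoplus_i\mathcal Hom(E^{\otimes p_i},(\det E)^{n_i})$. An $H$-structure gives a section of $W(E)$ outside a finite set, equal to $s_0$ on $\linf$, and it extends to $S$ by Hartogs' theorem. Such a section is unique by $(*)$. Conversely, such a section takes values in the orbit wherever $E$ is locally free. To see this, apply $(*)$ to a finite-dimensional $GL(V)$-stable space of equations of the orbit.

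For the universal sheaf $\mathcal E$, the functor of sections of $W(\mathcal E)$ is represented by a linear scheme over $\cM(S)$ \cite[7.7.8]{EGA}. Restriction to $\linf$ maps it linearly to $\cM(S)\times W$. This map is injective on fibers, hence a closed embedding. Take $\cN(S)$ to be the preimage of $\cM(S)\times\{s_0\}$.

(2) Let $\h_E$ be the adjoint bundle of $E\in\cB(S)$. By $(*)$ and Serre duality,
\begin{equation}\label{eq:van}
H^0(S,\h_E(-\linf))=H^2(S,\h_E(-\linf))=0 .
\end{equation}
So the deformations of framed $H$-bundles are unobstructed.

(3) At a fixed point, $T$ acts by automorphisms of the $H$-bundle. By rigidity of tori, its action on every fiber is conjugate to the standard one, as it is on $\linf$. This reduces the bundle to the centralizer of $T$, which is $T$. A line bundle trivial on $\linf$ is trivial on $\PP$, and is a power of $\cO(C)$ on $\hP$.
\end{proof}

The \emph{instanton number} of a sheaf is
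$$n(E)=\frac1\iota\int_S\Big(c_2(E)-\frac{N-1}{2N}c_1(E)^2\Big).$$
Thus $n(E_k)=(k,k)/2$. A bundle $E\in\cB(\PP)$ descends topologically to $S^4=\PP/\linf$, and $n(E)$ is its class in $\pi_3(H)=\Z$. Hence $\cB:=\cB(\PP)=\bigsqcup_{n\in\Z_{\ge0}}\cB_n$. Here $\cB_n$ is the moduli space of framed $\g$-instantons of number $n$, and $\cB_0$ is a point.

\subsection{The partition function}

\begin{definition}
The instanton partition function of $\g$ with adjoint matter is
$$\Zi(a)=\sum_{n\ge0}q^n\,I(1_{\cB_n}).$$
Its perturbative factor is
$$
\Zp=\exp\sum_{\alpha>0}\Lambda_{\alpha(a)}[\gamma],\qquad
\gamma(t)=\frac{\sinh\frac{mt}2\,\sinh\frac{(m-\hbar)t}2}{\sinh\frac{\e_1t}2\,\sinh\frac{\e_2t}2}.
$$
The full partition function is $\cZ=\cZ_\g=\Zp\Zi$, where each coefficient of $\Zi$ is expanded at large $a$.
\end{definition}

The series $\Zp$ is the asymptotic expansion of the usual product of double gamma functions (cf. \cite{NO}). Both factors are symmetric in $\e_1,\e_2$.

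\begin{remark}
Counting pointlike instantons changes $\Zi$ only by a factor independent of $a$. Indeed, let $\psi$ be an invariant constructible function on the symmetric powers of $\C^2$. Consider the function on $\bigsqcup M_0(c)$ which equals $\psi(z)$ at $(E',z)$ if $E'\in\cB$, and is zero otherwise. It is the pushforward of $1_\cB\boxtimes\psi$ under the addition maps, which are finite. So its generating series is $\Zi$ times that of $\psi$.

In type $A_{N-1}$ the pushforward of $1_{\cM(\PP)}$ is such a function. Letting $a\to\infty$ and using the rank one formula of \cite{CO}, we find that Nekrasov's function equals $\Zi\cdot\prod_{j\ge1}(1-q^j)^{N(\kappa-1)}$. In every type, \eqref{eq:res} shows that the coefficient of $(-m)^{\dim\cB_n}$ in $I(1_{\cB_n})$ is the equivariant volume which defines the pure gauge theory in \cite{Br}.
\end{remark}

\begin{lemma}\label{lem:adm}
We have
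$$\cZ=\Pi^\kappa\sum_{d\ge0}Z_d=\Pi^\kappa\exp\sum_{d\ge1}F_d,$$
where $Z_0=1$, and where for $d\ge1$ the series $Z_d,F_d\in\cR_d[[q]]$ vanish at $m=0$ and at $m=\e_1$.
\end{lemma}

\begin{proof}
For $\Zp$, note that $\gamma(0)=-\kappa$ and that $\gamma$ is constant in $t$ when $m=0$ or $m=\e_1$. Now let $n>0$. By Lemmas~\ref{lem:csm}(2) and \ref{lem:N}(3), $I(1_{\cB_n})$ is divisible by $m$, and its expansion has only terms of negative degree.

Translations in the first coordinate of $\C^2$ act on $\cM(\PP)$ and preserve $\cB_n$. Take the first coordinate of the center of mass, that is, the normalized trace of the first ADHM matrix. It splits the part of $\cM(\PP)$ containing $\cB_n$ equivariantly as $\C\times\cM'$, and $1_{\cB_n}$ is pulled back from $\cM'$. Therefore $I(1_{\cB_n})$ has the factor $(\e_1-m)/\e_1$.
\end{proof}

\subsection{The main theorem}

A quasimodular form for $\Gamma_0(r)$ is uniquely a polynomial in the Eisenstein series $E_2=1-24q-\cdots$ with modular coefficients \cite{KZ}. This defines $\partial/\partial E_2$.

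\begin{theorem}\label{th:main}
Let $\g$ be of type $A,B,C,D,E_6$ or $E_7$.

(1) $F_d=0$ for odd $d$. For even $d$, the series $\e_1\e_2F_d$ is a finite sum of products of a quasimodular form of weight $d$ for $\Gamma_0(r)$, a polynomial in $\e_1,\e_2,m$, and an element of $R_d$ with poles only on root hyperplanes.

(2) The modular anomaly equation holds:
$$\frac{\partial\cZ_\g}{\partial E_2}=\frac{\e_1\e_2}{24}\nabla^2\cZ_\g .$$

(3) The Montonen-Olive duality holds. If $Z_d$ are the coefficients of $\cZ_\g$, then
$$
\Pi^\kappa\sum_{d\ge0}(\sqrt r\,\tau)^{-d}Z_d\Big(-\frac1{r\tau}\Big)
=\exp\Big(\frac{\e_1\e_2}{4\pi i\tau}\nabla^2\Big)\cZ_{{}^L\g}(\tau).
$$
\end{theorem}

\begin{remark}
By (1), the prepotential $f=-\lim_{\e_1,\e_2\to0}\e_1\e_2\log\cZ$ exists. By (2), it satisfies $\partial f/\partial E_2+\frac1{24}(\nabla f,\nabla f)=0$. This is \cite[(2.31)]{B2} in our normalization of the invariant form.

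Multiply both partition functions by the classical factor $q^{-(a,a)/2\e_1\e_2}$. Then (3) says that the function of $\g$ at $-1/r\tau$ is, up to a factor independent of $a$, the stationary phase expansion of the Fourier transform of the function of ${}^L\g$ at $\tau$. The kernel is $\exp\big(2\pi i(a,b)/\sqrt r\,\e_1\e_2\big)$.
\end{remark}

\section{The blowup formula}\label{sec:blowup}

\subsection{The statement}

Let $\h_k$ be the adjoint bundle of $E_k$. Put
$$
L_k=H^1(\hP,\h_k(-\linf))=\bigoplus_{\alpha}\g_\alpha\otimes H^1\big(\cO(\alpha(k)C-\linf)\big),
$$
and let $e_k=\prod(w-m)/w$, the product being over the weights of $L_k$.

\begin{theorem}\label{th:blowup}
For every $\nu\in P^\vee/Q^\vee$,
$$
\sum_{k\in\nu}q^{(k,k)/2}\,e_k\,\Zi^{(1)}(a+\e_1k)\,\Zi^{(2)}(a+\e_2k)=\theta_\nu\,\Zi(a).
$$
\end{theorem}

A sheaf in $\cN(\hP)$ restricts to an $H$-bundle on a general fiber of the ruling of $\hP$. We call the degree of this bundle, an element of $\pi_1(H)=X_*(T)/Q^\vee$, the \emph{type} of the sheaf. The type is locally constant, $E_k$ has type $k$, and the type of a bundle is minus its degree on $C$.

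We lift $\nu$ to the element of $X_*(T)/Q^\vee$ with $0\le\operatorname{tr}_V\nu<N$ and keep the same letter for it. Let $\widehat\cB_{\nu,n}$ be the part of $\widehat\cB:=\cB(\hP)$ of type $\nu$ and instanton number $n$. We shall compute
$$\widehat Z_\nu=\sum_nq^nI(1_{\widehat\cB_{\nu,n}})$$
in two ways.

\subsection{Modifications along the exceptional curve}

\begin{lemma}\label{lem:hecke}
We have $\widehat Z_\nu=\theta_\nu\Zi$.
\end{lemma}

\begin{proof}
If $E\in\widehat\cB$, then the $H$-structure extends to $(p_*E)^{\vee\vee}$, because $GL(V)/H$ is affine. For $E'\in\cB_{n'}$, let $\Phi_n(E')$ be the variety of those $E\in\widehat\cB_{\nu,n}$ with $(p_*E)^{\vee\vee}=E'$. We claim that
\begin{equation}\label{eq:euler}
\chi(\Phi_n(E'))=\#\{k\in\nu\mid (k,k)/2=n-n'\}.
\end{equation}
Granting this, $\varpi_*1_{\widehat\cB_{\nu,n}}$ is the sum over $n'$ of these numbers times the pushforward of $1_{\cB_{n'}}$ to $M_0(c)$, where we add the appropriate multiple of the origin. The lemma follows, since $I$ is invariant under proper pushforward.

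Each $E\in\Phi_n(E')$ is identified with $p^*E'$ outside $C$, uniquely by $(*)$. Hence $p^*E'(-bC)\subset E\subset p^*E'(bC)$ for some $b$. For fixed $b$, these $E$ form a locally closed subset $\Phi_{n,b}(E')$ of a Quot scheme of $p^*E'(bC)|_{2bC}$, and this subset maps injectively to $\Phi_n(E')$. The images are constructible, increase with $b$, and exhaust $\Phi_n(E')$. As $\C$ is uncountable, the map is bijective for large $b$. It then preserves the Euler characteristic.

Trivialize the $H$-bundle $E'$ over $\widehat\cO_{\PP,0}$. This identifies the Quot scheme with the one for $V\otimes\cO$. Local freeness, the extension of the $H$-structure across $C$, and the degree on $C$ can all be tested on the blowup of $\operatorname{Spec}\widehat\cO_{\PP,0}$. Therefore $\Phi_{n,b}(E')\cong\Phi_{n-n',b}(V\otimes\cO)$, and it suffices to prove \eqref{eq:euler} for the trivial bundle. In that case $T$ acts on $\Phi_n$, and the Euler characteristic is that of the fixed locus. Now \eqref{eq:euler} follows from Lemma~\ref{lem:N}(3).
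\end{proof}

\subsection{Factorization at the fixed points}

Let $U_1,U_2\cong\C^2$ be the toric charts of $\hP$ centered at the two fixed points $p_1,p_2\in C$. Their tangent weights are $(\e_1,\e_2-\e_1)$ and $(\e_1-\e_2,\e_2)$, and $\cO(C)$ has weight $\e_i$ at $p_i$.

Let $E$ be a $\TT$-fixed point of $\cN(\hP)$. Then $E^{\vee\vee}=E_k$ for some $k$, by Lemma~\ref{lem:N}(3). Conversely, every invariant subsheaf of $E_k$ with quotient supported at $p_1,p_2$ is a fixed point. We trivialize $E_k$ on $U_i$ by the equation of $C$. In this way the fixed points of type $\nu$ correspond to the triples $(k,G_1,G_2)$, where $k\in\nu$ and $G_1,G_2$ are fixed points of $\cN(\PP)$. We have
$$E|_{U_i}=G_i|_{\C^2},\qquad n(E)=(k,k)/2+n(G_1)+n(G_2).$$
The first identification respects the $H$-structures. It is equivariant if $\TT$ acts on $G_i$ through the automorphism $\sigma_i$ with $\sigma_i^*f=f^{(i)}(a+\e_ik)$.

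\begin{lemma}\label{lem:local}
For $E=(k,G_1,G_2)$ we have
$$I_E(1_{\widehat\cB})=e_k\cdot\sigma_1^*I_{G_1}(1_\cB)\cdot\sigma_2^*I_{G_2}(1_\cB).$$
\end{lemma}

\begin{proof}
Let $(A,\mathfrak m)$ be the completed local ring of $\cN(\hP)$ at $E$. Let $(A',\mathfrak m')$ be that of $\cN(\PP)\times\cN(\PP)\times L_k$ at $(G_1,G_2,0)$, where $\TT$ acts on the first two factors through $\sigma_1$ and $\sigma_2$. By Lemma~\ref{lem:csm}(1), it suffices to find an equivariant isomorphism $A\cong A'$ which matches $\widehat\cB$ with $\cB\times\cB\times L_k$.

By a \emph{local deformation} over a local Artin algebra we mean flat deformations of $E|_{U_1}$ and $E|_{U_2}$ together with their $H$-structures. The universal sheaves give equivariant local deformations over $A/\mathfrak m^j$ and $A'/\mathfrak m'^j$ for all $j$, the latter being constant along $L_k$.

\emph{Step 1. Both families are versal, also in the equivariant sense.} For $A$ this means the following. Let $\tilde R\to R$ be a surjection of local Artin algebras, and suppose the local deformation induced by a map $A\to R$ is extended to $\tilde R$. Then the extension is induced by a lift $A\to\tilde R$. If $\TT$ acts on all the data, the lift and the identification can be chosen equivariant.

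We may assume that the kernel $J$ is killed by the maximal ideal. Let $U_3,U_4$ be the other two toric charts. They are affine, as are all the intersections $U_i\cap U_j$ with $i\ne j$, and none of these sets contains $p_1$ or $p_2$. On them the given family over $R$ is a framed $H$-bundle. So it can be lifted to $\tilde R$ on $U_3$ and $U_4$, and the four lifts are isomorphic on the intersections. The obstruction to gluing lies in $H^2(\hP,\h_k(-\linf))\otimes J$, which is zero by \eqref{eq:van}. Gluing gives the required lift, by Lemma~\ref{lem:N}(1).

The same argument works equivariantly, since the charts are invariant and taking $\TT$-invariants is exact. Applied to $G_1$ and $G_2$ on $\PP$, it proves the assertion for $A'$.

\emph{Step 2. The tangent spaces agree.} By Step 1, the tangent spaces of $A$ and $A'$ map equivariantly onto the space $\mathcal T$ of first order local deformations. Let $\mathcal A\subset\h_k$ be the subsheaf preserving $E$. Then $\h_k/\mathcal A=\mathcal Q_1\oplus\mathcal Q_2$, where $\mathcal Q_i$ has finite length and is supported at $p_i$. The kernel for $A$ consists of the locally trivial deformations, so it is $H^1(\mathcal A(-\linf))$. By \eqref{eq:van} there is an exact sequence
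$$0\to H^0(\mathcal Q_1)\oplus H^0(\mathcal Q_2)\to H^1(\mathcal A(-\linf))\to L_k\to0 .$$
Since $\cO_{\PP}(-1)$ has no cohomology, the same computation for $G_i$ gives the kernel $H^0(\mathcal Q_i)$. So the kernels for $A$ and $A'$ are isomorphic $\TT$-modules.

By complete reducibility, there is an equivariant isomorphism of tangent spaces over $\mathcal T$. In other words, there is an equivariant isomorphism $u_1:A/\mathfrak m^2\to A'/\mathfrak m'^2$ under which the two local deformations become isomorphic. Averaging over $\TT$ makes the latter isomorphism equivariant too.

\emph{Step 3. The rings agree.} By Step 1, $u_1$ lifts order by order to an equivariant map $u:A\to A'$ compatible with the local deformations. Likewise $u_1^{-1}$ lifts to a map $v:A'\to A$. Both are surjective, being so on cotangent spaces. A surjective endomorphism of a Noetherian ring is injective, so $vu$ is injective. Thus $u$ is an isomorphism.

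\emph{Step 4. The open sets agree.} For a family of sheaves, let $\Sigma$ be the subscheme defined by its $N$th Fitting ideal, that is, the locus where it is not locally free. It is finite over the base. The zeroth Fitting ideal of the pushforward of $\cO_\Sigma$ cuts out the sheaves which are not bundles. This ideal commutes with base change, and modulo $\mathfrak m^j$ it depends only on the local deformation. Hence $u$ carries it to the product of the corresponding ideals for $G_1$ and $G_2$. This product cuts out the complement of $\cB\times\cB\times L_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:blowup}]
Multiply the formula of Lemma~\ref{lem:local} by $q^{n(E)}$ and sum over the triples $(k,G_1,G_2)$. This identifies $\widehat Z_\nu$ with the left side. Lemma~\ref{lem:hecke} identifies it with the right side.
\end{proof}

\subsection{The blowup equations for $\cZ$}

For a power series $g$ on $\mathfrak t$, put
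$$\mathsf B_g(Y)=g(\e_1\nabla_{a'}+\e_2\nabla_{a''})\,Y^{(1)}(a')\,Y^{(2)}(a'')\big|_{a'=a''=a}.$$
As $\mathsf T\kappa=0$, this is again $\Pi^\kappa$ times a series in the $\cR_d$. We say that $Y$ \emph{solves the equation with kernel $g$} if
\begin{equation}\label{eq:Bg}
\mathsf B_g(Y)=g(0)\,Y .
\end{equation}
This condition is linear in $g$.

\begin{prop}\label{prop:full}
As a series in $q$, $\cZ$ solves the equation with kernel $\vartheta_\nu$ for every $\nu$.
\end{prop}

\begin{proof}
By Theorem~\ref{th:blowup} and Taylor's formula, it suffices to show that
\begin{equation}\label{eq:pert}
e_k=\Zp^{(1)}(a+\e_1k)\,\Zp^{(2)}(a+\e_2k)/\Zp(a).
\end{equation}
Let $\alpha$ be a root, $x=\alpha(a)$ and $j=\alpha(k)$. The corresponding weights of $L_k$ have the form $x+c$. Compare the fixed point formulas for $\chi(\hP,\cO(jC-\linf))$ and for $\chi(\PP,\cO(-\linf))=0$. The contributions from $\linf$ agree, so
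$$\sum_ce^{-ct}=\eta-e^{-j\e_1t}\eta^{(1)}-e^{-j\e_2t}\eta^{(2)},\qquad \eta=\frac1{(1-e^{\e_1t})(1-e^{\e_2t})}.$$
By \eqref{eq:shift}, $\log\frac{x+c-m}{x+c}=\Lambda_x[e^{-ct}(1-e^{mt})]$. Put $\beta(t)=(e^{mt}-1)\eta$. Then $\alpha$ contributes
$$\Lambda_x\big[e^{-j\e_1t}\beta^{(1)}+e^{-j\e_2t}\beta^{(2)}-\beta\big]$$
to $\log e_k$, and the series in brackets has no constant term. The root $-\alpha$ contributes the same expression with $\beta(-t)$ in place of $\beta(t)$. Since $\beta(t)+\beta(-t)=\gamma(t)$, another use of \eqref{eq:shift} gives \eqref{eq:pert}.
\end{proof}

\section{Solutions of the blowup equations}\label{sec:unique}

\subsection{Uniqueness and convergence}

\begin{theorem}\label{th:unique}
(1) For each $\tau$ in the upper half plane, at most one admissible series solves the equations with kernels $\vartheta_\nu(\tau,\cdot)$ for all $\nu\in P^\vee/Q^\vee$.

(2) Each series $F_d$ has coefficients in a finite-dimensional subspace of $\cR_d$ and converges for $|q|<1$. Thus $\cZ(\tau)$ is the solution in (1).

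(3) $\e_1\e_2F_d$ is a polynomial in $\e_1,\e_2,m$, and as a function of $a$ it has poles only on root hyperplanes.
\end{theorem}

The proof is a recursion on $d$, governed by $\mathsf T$ and the operator
$$\mathsf Mf=\nabla^2\mathsf U_2f+2m\,(\nabla\log\Pi,\nabla\mathsf U_1f).$$

\subsection{The linearized equations}

Call $f$ \emph{tame} if $\e_1\e_2f$ is a symmetric polynomial in $\e_1,\e_2$. For instance, $\kappa$ is tame. If $f$ is tame, then $\mathsf Tf$ and all the $\mathsf U_jf$ are polynomials in $\e_1,\e_2$, because their residues along $\e_1=0$, $\e_2=0$ and $\e_1=\e_2$ vanish.

\begin{lemma}\label{lem:lin}
Let $f\in\cR_d$ with $d\ge1$.

(1) Suppose $f$ vanishes at $m=\e_1$. If $\mathsf Tf$ and $\mathsf Mf$ have no pole along a hyperplane of $\mathfrak t$, then neither has $f$. In particular, $\mathsf Tf=\mathsf Mf=0$ implies $f=0$.

(2) Suppose $f$ is symmetric in $\e_1,\e_2$ and has poles in $a$ only on root hyperplanes. If $\mathsf Tf$ and $\mathsf Mf$ are polynomials in $\e_1,\e_2$, then $f$ is tame.
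\end{lemma}

\begin{proof}
Suppose $f$ has a pole of order $j\ge1$ along $\lambda=0$. The form $\lambda$ is real, so $(\lambda,\lambda)\ne0$. Let $g\in K[m]$, $g\neq0$, be the value of $\lambda^jf$ at a general point of the hyperplane. Put $s=2m/(j+1)$ if it is a root hyperplane, and $s=0$ otherwise. At the same point, the values of $\lambda^j\mathsf Tf$ and $\lambda^{j+2}\mathsf Mf$ are $A$ and $j(j+1)(\lambda,\lambda)B$, where
$$A=g^{(1)}+g^{(2)}-g,\qquad B=\e_1(\e_1-s)g^{(1)}+\e_2(\e_2-s)g^{(2)}.$$
Put $G=\e_1\e_2g/(\hbar-s)$. Eliminating $g^{(2)}$, respectively $g^{(1)}$, gives
\begin{equation}\label{eq:G}
\begin{aligned}
G-G^{(1)}&=\frac{\e_1\big(B-\e_2(\e_2-s)A\big)}{(\e_2-s)(\hbar-s)},\\
G-G^{(2)}&=\frac{\e_2\big(B-\e_1(\e_1-s)A\big)}{(\e_1-s)(\hbar-s)}.
\end{aligned}
\end{equation}

(1) Here $A=B=0$. The rational function $G$ is invariant under $\e_2\mapsto\e_2-\e_1$, so it is independent of $\e_2$. In the same way it is independent of $\e_1$. Thus
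\begin{equation}\label{eq:kernel}
g=G(m)\,\frac{\hbar-s}{\e_1\e_2}.
\end{equation}
Setting $m=\e_1$ gives $G=0$, a contradiction. For the last assertion, note that a function of negative degree without poles is zero.

(2) Choose a linear complement $K'$ to the tame elements in the space of symmetric elements of $K$. After subtracting a tame function, we may assume $f\in K'[m]\otimes R_d$. If $f\ne0$, it has a pole along a root hyperplane. Then $0\ne g\in K'[m]$, the functions $A$ and $B$ are polynomials, and $s$ is a nonzero multiple of $m$.

Let $\Gamma$ be the union of those curves in the $(\e_1,\e_2)$-plane along which $G$ has a pole for all $m$. The right sides of \eqref{eq:G} have no such poles. So $\Gamma$ is invariant under both substitutions. A curve invariant under the first is a union of lines $\e_1={\rm const}$, and a curve invariant under the second is a union of lines $\e_2={\rm const}$. Hence $\Gamma$ is empty. It follows that $\e_1\e_2g=(\hbar-s)G\in K[m]$ is a polynomial. So $g$ is tame, a contradiction.
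\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{th:unique}]
Let $Y=\Pi^\kappa e^F$, with $F=\sum_{d\ge1}F_d$, be an admissible solution, either at a fixed $\tau$ or as a series in $q$. For $g=e^{(k,\xi)}$ we have
$$\frac{\mathsf B_g(Y)}{\mathsf B_1(Y)}=\exp\sum_{j\ge1}\frac{(k,\nabla)^j}{j!}\,\mathsf U_j\log Y .$$
For $g=(\xi,\xi)$ the ratio is therefore $\nabla^2\mathsf U_2\log Y+(\nabla\mathsf U_1\log Y,\nabla\mathsf U_1\log Y)$. By \eqref{eq:kappa}, the part of it not involving $F$ is $m^2\nabla^2\Pi/\Pi=0$. Divide \eqref{eq:Bg} by $\mathsf B_1(Y)$ and use \eqref{eq:taylor}. We get
\begin{equation}\label{eq:log}
\theta_\nu\big(1-e^{-\mathsf TF}\big)+\frac{\theta_\nu'}l\big(\mathsf MF+(\nabla\mathsf U_1F,\nabla\mathsf U_1F)\big)+X_\nu=0,
\end{equation}
where $X_\nu$ comes from the terms of $\vartheta_\nu$ of order at least $3$ in $\xi$. The two expressions in large parentheses do not depend on $\nu$. Each term of $X_\nu$ contains at least three derivatives, so its component of degree $-d$ involves only the $F_c$ with $c\le d-3$.

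Take \eqref{eq:log} for two cosets $\nu,\mu$ and apply Cramer's rule in degrees $-d$ and $-d-2$. This gives
\begin{equation}\label{eq:rec}
w_{\nu\mu}\,\mathsf TF_d=\Psi_{\nu\mu,d},\qquad w_{\nu\mu}\,\mathsf MF_d=\Psi'_{\nu\mu,d}.
\end{equation}
The right sides are universal polynomials in the Taylor coefficients of $\vartheta_\nu$ and $\vartheta_\mu$, in the derivatives of positive order of $(\mathsf U_j\kappa)\log\Pi$, and in $\mathsf TF_c$, $\mathsf U_jF_c$ and their derivatives for $c<d$.

(1) At the given $\tau$, some $w_{\nu\mu}$ is nonzero by Lemma~\ref{lem:wr}. So \eqref{eq:rec} and Lemma~\ref{lem:lin}(1) determine $F_d$ by induction.

(2) Apply \eqref{eq:rec} to $Y=\cZ$, as we may by Lemma~\ref{lem:adm} and Proposition~\ref{prop:full}. Fix $b$ such that all $\vartheta_\nu$ are series in $q^{1/b}$, and let $\mathcal H$ be the ring of power series in $q^{1/b}$ converging in the unit disc. Assume $F_c\in\cR_c\otimes\mathcal H$ for $c<d$. Then the right sides of \eqref{eq:rec} lie in $\cR_d\otimes\mathcal H$ and $\cR_{d+2}\otimes\mathcal H$.

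By Lemma~\ref{lem:lin}(1), the map $(\mathsf T,\mathsf M)$ has a $\C$-linear left inverse on the elements of $\cR_d$ vanishing at $m=\e_1$. Hence $w_{\nu\mu}F_d\in\cR_d\otimes\mathcal H$ for all $\nu,\mu$. So $F_d$ has only finitely many nonzero coordinates in a basis of $\cR_d$. Each coordinate is the Taylor series of a meromorphic function on the disc whose poles are common zeros of the $w_{\nu\mu}$ other than the origin. By Lemma~\ref{lem:wr} there are none.

(3) Fix $\tau$ and choose $w_{\nu\mu}(\tau)\ne0$. Assume that the $F_c$ with $c<d$ are tame and have poles only on root hyperplanes. By \eqref{eq:rec}, $\mathsf TF_d$ and $\mathsf MF_d$ are polynomials in $\e_1,\e_2$ with poles only on root hyperplanes. Now apply both parts of Lemma~\ref{lem:lin}.
\end{proof}

\section{The duality}\label{sec:dual}

\subsection{The heat operator}

For $c\in\C$, put $\mathsf H_c=\exp(c\,\e_1\e_2\nabla^2)$.

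\begin{lemma}\label{lem:heat}
If an admissible series $Y$ solves the equation with kernel $g$, then $\mathsf H_cY$ is admissible and solves the equation with kernel $e^{c(\xi,\xi)}g$.
\end{lemma}

\begin{proof}
The operator $\nabla^2$ lowers degrees, so $\mathsf H_cY$ is defined. At $m=\e_1$ we have $Y=\Pi$, which is harmonic. So $\mathsf H_cY$ is admissible. In the identity
$$\e_1\e_2(x+y)^2=\e_1(\e_2-\e_1)x^2+(\e_1-\e_2)\e_2y^2+(\e_1x+\e_2y)^2$$
put $x=\nabla_{a'}$ and $y=\nabla_{a''}$, and exponentiate. On the diagonal $x+y$ becomes $\nabla$, so
$\mathsf H_c\mathsf B_g(Y)=\mathsf B_{e^{c(\xi,\xi)}g}(\mathsf H_cY)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We start with (3). Fix $\tau$ and let $Y$ be the left side. By Theorem~\ref{th:unique}(2) it is an admissible series. It arises from $\cZ_\g(-1/r\tau)$ by rescaling $a$, so it solves the equations with kernels $\vartheta_\nu(-1/r\tau,\xi/\sqrt r\,\tau)$. By \eqref{eq:poisson} and linearity in the kernel, it solves those with kernels $e^{(\xi,\xi)/4\pi i\tau}\,{}^L\vartheta_\mu(\tau,\xi)$ for all $\mu$.

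By Lemma~\ref{lem:heat}, $\mathsf H_{-1/4\pi i\tau}Y$ is then an admissible solution of the equations of ${}^L\g$ at $\tau$. By Theorem~\ref{th:unique} it equals $\cZ_{{}^L\g}(\tau)$. This proves (3).

Put $y=\operatorname{Im}\tau$ and write $\mathsf H_{-1/8\pi y}\cZ_\g(\tau)=\Pi^\kappa\sum_dZ^*_{\g,d}(\tau)$. Each $Z^*_{\g,d}$ takes values in a finite-dimensional space. It is a polynomial in $1/y$ with constant term $Z_d$, and its coefficients are power series in $q$ converging in the unit disc. The imaginary part $y'$ of $-1/r\tau$ satisfies
$$-\frac1{8\pi y'\,r\tau^2}+\frac1{4\pi i\tau}=-\frac1{8\pi y}.$$
Hence (3) is equivalent to
\begin{equation}\label{eq:fricke}
Z^*_{\g,d}(-1/r\tau)=(\sqrt r\,\tau)^d\,Z^*_{{}^L\g,d}(\tau).
\end{equation}
The same holds with $\g$ and ${}^L\g$ exchanged. Applying it twice gives $Z^*_{\g,d}=(-1)^dZ^*_{\g,d}$, so the odd terms vanish.

Both $Z^*_{\g,d}$ and $Z^*_{{}^L\g,d}$ are invariant under $\tau\mapsto\tau+1$. By \eqref{eq:fricke}, $Z^*_{\g,d}$ therefore transforms with weight $d$ under
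$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-r&1\end{smallmatrix}\right)$.
Together with $-1$, these generate $\Gamma_0(r)$. The function is bounded at the cusp $\infty$, and by \eqref{eq:fricke} it is bounded in weight $d$ at the cusp $0$. So it is an almost holomorphic modular form.

By \cite{KZ}, such a form is a polynomial in $E_2-3/\pi y$ with modular coefficients. Thus $Z_d$ is quasimodular of weight $d$, and so is $F_d$. Together with Theorem~\ref{th:unique}(3), this proves (1). Moreover,
$$\exp\Big(-\frac3{\pi y}\frac\partial{\partial E_2}\Big)\cZ_\g=\mathsf H_{-1/8\pi y}\cZ_\g .$$
The coefficient of $1/y$ gives (2).
\end{proof}

\subsection{The first coefficient}\label{sec:first}

Put $r_\alpha=2/(\alpha,\alpha)$. A quasimodular form of weight $2$ for $\Gamma_0(r)$ is determined by its constant term and its $E_2$-derivative. For $Z_2$, the first is read off from $\Zp$ and the second from Theorem~\ref{th:main}(2). Since $\partial E_2(2\tau)/\partial E_2=\frac12$, we obtain
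$$
Z_2=\frac{m(m-\e_1)(m-\e_2)(m-\hbar)}{12\,\e_1\e_2}\sum_{\alpha>0}\frac{E_2(r_\alpha\tau)}{\alpha(a)^2}.
$$
In type $B$, let $\Sigma_L$ and $\Sigma_S$ be the sums of $\alpha(a)^{-2}$ over all long roots and over all short roots. The instanton part of the $m^4$ term of the prepotential is then $m^4\big(q\Sigma_L+q^2(3\Sigma_L+\Sigma_S)+\cdots\big)$. This agrees with the contour integral computation in \cite[(3.12)]{B2}.

\subsection{The term linear in the mass}

The normalized Bloch-Okounkov $1$-point function \cite{BO} is $1/\Theta(z;q)$, where
$$\Theta(z;q)=(z^{1/2}-z^{-1/2})\prod_{j\ge1}\frac{(1-q^jz)(1-q^jz^{-1})}{(1-q^j)^2}.$$

\begin{prop}
For every $\g$ as in Theorem~\ref{th:main},
$$
\frac{\partial\log\cZ_\g}{\partial m}\Big|_{m=0}
=-\sum_{\alpha>0}\Lambda_{\alpha(a)}\left[\frac{t\;\Theta(e^{\hbar t};q^{r_\alpha})}{\Theta(e^{\e_1t};q^{r_\alpha})\,\Theta(e^{\e_2t};q^{r_\alpha})}\right].
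$$
\end{prop}

\begin{proof}
Both sides begin with $\frac\hbar{\e_1\e_2}\log\Pi$. By Lemma~\ref{lem:adm} and Proposition~\ref{prop:full}, the left side satisfies the linear equations
\begin{equation}\label{eq:linear}
\sum_{k\in\nu}q^{(k,k)/2}\big(f^{(1)}(a+\e_1k)+f^{(2)}(a+\e_2k)-f(a)\big)=0 .
\end{equation}

Fix $\alpha$ and put $\sigma(x)=\Theta(e^x;q^{r_\alpha})$ and $h(x)=\vartheta_\nu(\tau,x\alpha)$. The coset $\nu$ is stable under the reflection in $\alpha$ and under translation by $\alpha^\vee$. So $h/\sigma^2$ is an even elliptic function with periods $2\pi i$ and $2\pi ir_\alpha\tau$, and it equals $h(0)\wp+{\rm const}$. The classical formula for $\wp(x_1)-\wp(x_2)$ gives
$$
\frac{h(x_1)\sigma(x_2)}{\sigma(x_1)\sigma(x_2-x_1)}+\frac{h(x_2)\sigma(x_1)}{\sigma(x_1-x_2)\sigma(x_2)}
=\frac{h(0)\sigma(x_1+x_2)}{\sigma(x_1)\sigma(x_2)} .
$$
Put $x_i=\e_it$. By \eqref{eq:shift}, each summand on the right side of the proposition satisfies \eqref{eq:linear}.

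Suppose the two sides differ, and let $\delta$, of degree $-d<0$, be the first nonzero component of the difference. By \eqref{eq:taylor}, \eqref{eq:linear} and Lemma~\ref{lem:wr}, we have $\mathsf T\delta=\nabla^2\mathsf U_2\delta=0$. The computation leading to \eqref{eq:kernel}, now with $s=0$, shows that the leading polar coefficient of $\delta$ is a nonzero constant times $\hbar/\e_1\e_2$. But both sides are homogeneous of total degree $-1$ in $a,\e_1,\e_2$, apart from the logarithm. So $\delta$ has degree $d-1\ge0$ in $\e_1,\e_2$, a contradiction.
\end{proof}

\begin{thebibliography}{MNW}

\bibitem[B1]{B1} M.~Bill\`o, M.~Frau, F.~Fucito, A.~Lerda and J.~F.~Morales, \emph{S-duality and the prepotential in $\mathcal N=2^\star$ theories (I): the ADE algebras}, arXiv:1507.07709.

\bibitem[B2]{B2} M.~Bill\`o, M.~Frau, F.~Fucito, A.~Lerda and J.~F.~Morales, \emph{S-duality and the prepotential in $\mathcal N=2^\star$ theories (II): the non-simply laced algebras}, arXiv:1507.08027.

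\bibitem[B3]{BFG} M.~Bill\`o, M.~Frau, L.~Gallot, A.~Lerda and I.~Pesando, \emph{Modular anomaly equation, heat kernel and S-duality in $N=2$ theories}, arXiv:1307.6648.

\bibitem[BO]{BO} S.~Bloch and A.~Okounkov, \emph{The character of the infinite wedge representation}, Adv. Math. \textbf{149} (2000), 1--60.

\bibitem[Br]{Br} A.~Braverman, \emph{Instanton counting via affine Lie algebras I}, arXiv:math/0401409.

\bibitem[CO]{CO} E.~Carlsson and A.~Okounkov, \emph{Exts and vertex operators}, Duke Math. J. \textbf{161} (2012), 1797--1815.

\bibitem[CW]{CW} S.-J.~Cheng and W.~Wang, \emph{The Bloch-Okounkov correlation functions at higher levels}, arXiv:math/0309186.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, seconde partie}, Publ. Math. IH\'ES \textbf{17} (1963).

\bibitem[GMM]{GMM} D.~Galakhov, A.~Mironov and A.~Morozov, \emph{S-duality as a beta-deformed Fourier transform}, arXiv:1205.4998.

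\bibitem[GNO]{GNO} P.~Goddard, J.~Nuyts and D.~Olive, \emph{Gauge theories and magnetic charge}, Nucl. Phys. B \textbf{125} (1977), 1--28.

\bibitem[GS]{GS} T.~G\'omez and I.~Sols, \emph{Moduli space of principal sheaves over projective varieties}, Ann. of Math. \textbf{161} (2005), 1037--1092.

\bibitem[HSW]{HSW} M.-x.~Huang, K.~Sun and X.~Wang, \emph{Blowup equations for refined topological strings}, arXiv:1711.09884.

\bibitem[Ka]{Ka} M.~Kapranov, \emph{The elliptic curve in the S-duality theory and Eisenstein series for Kac-Moody groups}, arXiv:math/0001005.

\bibitem[KLT]{KLT} N.~Kuhn, O.~Leigh and Y.~Tanaka, \emph{The blowup formula for the instanton part of Vafa-Witten invariants on projective surfaces}, arXiv:2205.12953.

\bibitem[KZ]{KZ} M.~Kaneko and D.~Zagier, \emph{A generalized Jacobi theta function and quasimodular forms}, in: The moduli space of curves, Progr. Math. \textbf{129}, Birkh\"auser, 1995, 165--172.

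\bibitem[Ma]{Ma} R.~MacPherson, \emph{Chern classes for singular algebraic varieties}, Ann. of Math. \textbf{100} (1974), 423--432.

\bibitem[MNW]{MNW} J.~Minahan, D.~Nemeschansky and N.~Warner, \emph{Instanton expansions for mass deformed $N=4$ super Yang-Mills theories}, Nucl. Phys. B \textbf{528} (1998), 109--132.

\bibitem[MO]{MO} C.~Montonen and D.~Olive, \emph{Magnetic monopoles as gauge particles?}, Phys. Lett. B \textbf{72} (1977), 117--120.

\bibitem[Nek]{Nek} N.~Nekrasov, \emph{Seiberg-Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. \textbf{7} (2003), 831--864.

\bibitem[Nem]{Nem} N.~Nemkov, \emph{S-duality as Fourier transform for arbitrary $\epsilon_1,\epsilon_2$}, arXiv:1307.0773.

\bibitem[NO]{NO} N.~Nekrasov and A.~Okounkov, \emph{Seiberg-Witten theory and random partitions}, in: The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006, 525--596.

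\bibitem[NY]{NY} H.~Nakajima and K.~Yoshioka, \emph{Instanton counting on blowup. I. 4-dimensional pure gauge theory}, Invent. Math. \textbf{162} (2005), 313--355.

\bibitem[Oh]{Oh} T.~Ohmoto, \emph{Equivariant Chern classes of singular algebraic varieties with group actions}, Math. Proc. Cambridge Philos. Soc. \textbf{140} (2006), 115--134.

\bibitem[Su]{Su} K.~Sun, \emph{Blowup equations and holomorphic anomaly equations}, arXiv:2112.14753.

\bibitem[Te]{Te} M.~Temkin, \emph{Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018), 455--504.

\bibitem[TW]{TW} D.~Taylor and W.~Wang, \emph{The Bloch-Okounkov correlation functions of classical type}, arXiv:math/0609036.

\bibitem[VW]{VW} C.~Vafa and E.~Witten, \emph{A strong coupling test of S-duality}, Nucl. Phys. B \textbf{431} (1994), 3--77.

\bibitem[We]{We} A.~Weber, \emph{Equivariant Chern classes and localization theorem}, J. Singul. \textbf{5} (2012), 153--176.

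\end{thebibliography}

\end{document}
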